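\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsfonts,mathtools,enumerate,hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\D{{\mathbb D}}
\def\cO{{\mathcal O}}
\def\cE{{\mathcal E}}
\def\cB{{\mathcal B}}
\def\cH{{\mathcal H}}
\def\Ab{\overline{\mathcal A}}
\def\Kb{\overline K}
\def\gl{\mathfrak{gl}}
\def\fa{\mathfrak a}
\def\fc{\mathfrak c}
\def\ff{\mathfrak f}
\def\fg{\mathfrak g}
\def\fh{\mathfrak h}
\def\fl{\mathfrak l}
\def\fn{\mathfrak n}
\def\fq{\mathfrak q}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
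\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sep}{sep}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\KS}{KS}

\begin{document}
\title[Uniform monodromy results]{Uniform monodromy results for ordinary abelian varieties and K3 surfaces with semi-stable reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a uniform version of Igusa's theorem in every dimension. Over function fields of characteristic $p$ and bounded genus, the $p$-adic monodromy groups of semi-stable ordinary abelian varieties of dimension $g$ form finitely many conjugacy classes in $\GL_g(\Z_p)$. No bound is placed on the height, the conductor or the degree of a polarisation. We deduce a uniform open image theorem at $p$ and a similar finiteness result for K3 surfaces.
\end{abstract}
\maketitle
\tableofcontents

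\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p$, let $C$ be a smooth projective connected curve over $k$, and put $K=k(C)$. For an ordinary abelian variety $A/K$ of dimension $g$, the Tate module $T_pA=\varprojlim A[p^n](\Kb)$ gives the monodromy representation
$$\rho_A:\Gal(K^{\sep}/K)\rightarrow \GL_g(\Z_p).$$
Its image is expected to be large \cite{Cha08}. We study how small it can become as $A$ varies.

For elliptic curves the answer follows from Igusa's theorem \cite{Igu}. Inertia at a supersingular point of the modular curve maps onto $\Z_p^\times$, and this makes the genus grow in the Igusa tower. Hence, for non-isotrivial $A$, the index of the image of $\rho_A$ is bounded in terms of $p$ and the genus of $C$.

In higher dimensions, Chai \cite{Cha00} asked for an analogue of Igusa's local theorem. Bhatnagar \cite{Bha24} described the local monodromy of abelian surfaces and K3 surfaces with bad reduction. She later showed, in any dimension, that inertia has finite index in the local Galois image at a supersingular place \cite{Bha26}. Globally, D'Addezio's parabolicity theorem \cite{DA23} determines the Zariski closure of the image of $\rho_A$. These results treat one abelian variety at a time, and they do not bound any index uniformly.

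Uniform results are known in other settings. Cadoret--Tamagawa \cite{CT} and Ambrosi \cite{Amb} prove uniform open image theorems for the fibres of a one-parameter family, at primes different from the characteristic. Looper--Yap \cite{LY} bound the rational torsion of all traceless abelian varieties of given dimension over a function field of characteristic zero. Gao--Gu \cite{GG} give another proof and treat $g=1$ in characteristic $p$. For $g\geq2$ we know of no earlier answer to the following question.

\begin{quest}\label{quest}
Do $p$, $g$ and the genus of $C$ determine the image of $\rho_A$ up to finitely many possibilities?
\end{quest}

\subsubsection{Main results} We answer Question \ref{quest} for all semi-stable $A$.

\begin{thm}[Uniform monodromy of abelian varieties]\label{main}
Fix a prime $p$ and integers $g,b$. There are finitely many closed subgroups of $\GL_g(\Z_p)$ with the following property. Let $k$ be any algebraically closed field of characteristic $p$, let $C/k$ have genus at most $b$, and let $A/K$ be an ordinary abelian variety of dimension $g$ with semi-stable reduction everywhere. Then the image of $\rho_A$ is conjugate in $\GL_g(\Z_p)$ to one of these subgroups.
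\end{thm}

The prime $p=2$ is allowed, and nothing is assumed about endomorphisms or about the Zariski closure of the image. Over a global function field, the theorem controls the geometric monodromy uniformly in the field of constants. The proof is not effective, and it uses semi-stability in an essential way.

\begin{cor}[Uniform open image]\label{open}
There is an integer $n=n(p,g,b)$ such that the following hold for all $A,A'$ over $K$ as in Theorem \ref{main}.
\begin{enumerate}
\item If $\rho_A$ has Zariski dense image in $\GL_g$, then the image contains every matrix congruent to $1$ modulo $p^n$.
\item If $A[p^n](\Kb)$ and $A'[p^n](\Kb)$ are isomorphic Galois modules, then so are $T_pA$ and $T_pA'$.
\end{enumerate}
\end{cor}

Next let $X$ be an ordinary $K$-point of the GSpin Shimura variety of a lattice of signature $(n,2)$ that is self-dual at $p$ \cite{MP}. Polarised K3 surfaces with spin structure give such points. As in \cite{Bha24}, write $\KS(X)$ for the Kuga--Satake abelian variety and $\rho_X$ for the rank $n$ representation given by the unit root part of the K3 crystal.

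\begin{cor}[Uniform monodromy of K3 surfaces]\label{k3}
Suppose that $C$ has genus at most $b$ and that $\KS(X)$ is semi-stable. Then the image of $\rho_X$ lies in one of finitely many conjugacy classes of subgroups of $\GL_n(\Z_p)$. These depend only on $p,n,b$, and not on the lattice.
\end{cor}

\subsubsection{Strategy of the proof} Take a sequence $A_i$ and let $\fh$ be the Lie algebra of the limit of the Galois images. The point is to show that the dimension does not drop in the limit.

After an isogeny, the height is bounded linearly by the number of bad places. So either the $A_i$ form a bounded family, or they have many mildly degenerate places. This dichotomy goes back to Hindry--Silverman \cite{HS} and is also the starting point of \cite{LY}. Each bad place gives a monodromy operator. By constructing sections that vanish deeply on part of the toroidal boundary, we show that the span of these operators does not collapse in the limit.

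Unlike their $\ell$-adic counterparts, these operators do not lie in $\fh$. They lie in the span $\fa^+$ of the Serre--Tate class. We define a second space $\fa^-$, which measures the failure of the slope filtration to be overconvergent along the sequence, and prove
$$[\fa^-,\fa^+]\subset\fh.$$
This takes the place of Igusa's local computation, and is in the spirit of Sen's description of the Lie algebra of inertia \cite{Sen}. Finally, if $\fa^-$ were too small, isogenies in the style of Tate and Zarhin would produce a new sequence whose monodromy operators do collapse.

\subsubsection{Organisation of the paper} Section \ref{review} collects known facts. Section \ref{heights} bounds heights up to isogeny, and Section \ref{operators} proves two results about the monodromy operators of a single abelian variety. Section \ref{sequences} studies these operators along a sequence. Section \ref{bracket} proves the bracket relation, and Section \ref{final} proves the main results.

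\section{Ordinary abelian varieties with semi-stable reduction}\label{review}
From now on all abelian varieties are ordinary and semi-stable. We write $b$ for the genus of $C$ and $S$ for the set of bad places of $A$.

\subsection{Serre--Tate classes}\label{ST} Put $\Lambda_0=\Hom(T_pA,\Z_p)$, $\Lambda_1=T_p(A^\vee)$, $\Lambda=\Lambda_0\oplus\Lambda_1$ and $V=\Lambda[1/p]$. Bases of $\Lambda$ will always respect the grading. Let $\rho$ be the Galois action on $\Lambda$ and $\Gamma(A)$ its image. Let $\mu$ be the projector onto $V_0$. It grades
$$\End(V)=\gl^-\oplus\gl^0\oplus\gl^+,\qquad \gl^+=\Hom(V_1,V_0),\quad \gl^-=\Hom(V_0,V_1).$$
Superscripts denote graded pieces, and a subscript $\Z$ denotes intersection with $\End(\Lambda)$.

Over $K^{\sep}$, the connected-\'etale sequence of $A[p^\infty]$ has a Galois invariant class
$$q\in\gl^+_\Z\otimes\varprojlim_n (K^{\sep})^\times/p^n,$$
which we write additively. Isogenies $A\to A'$ over $K$ of $p$-power degree correspond to graded lattices $\Lambda'\subset\Lambda$ that are stable under $\Gamma(A)$ and $q$. The Frobenius isogeny corresponds to $\Lambda_0\oplus p\Lambda_1$. The Kodaira--Spencer map is $d\log q$, so it vanishes exactly when $q\equiv0\bmod p$ \cite{Kat81}.

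\subsection{The Hodge bundle} Let $\omega_A$ be the Hodge bundle on $C$ and $h(A)=\deg\omega_A$. We have $h(A^\vee)=h(A)$ \cite{MB}. The Hasse invariant has $(p-1)h(A)$ zeros. Since $A$ is ordinary, $\omega_A$ is nef \cite{Ros}. Recall also Zarhin's trick: $(A\times A^\vee)^4$ has a principal polarisation.

\subsection{The Dieudonn\'e crystal}\label{crystal} Let $\D$ be the contravariant log Dieudonn\'e crystal of $A$ on $(C,S)$ \cite[\S\S4--5]{KT}. It is functorial in $A$. Its value $\cH$ on $C$ is an extension of $\omega_{A^\vee}^\vee$ by $\omega_A$. We evaluate it on Witt rings using the Teichm\"uller log structure. There is a canonical identification
\begin{equation}\label{can}
\D(W(\Kb))=\Lambda\otimes W(\Kb),
\end{equation}
under which Frobenius fixes $\Lambda_0$ and Verschiebung fixes $\Lambda_1$. We write $\sigma$ for the Frobenius of Witt vectors.

We use the standard description of the crystal of a Kummer extension (cf.\ \cite{Kat81}). On a divided power thickening of a $K^{\sep}$-algebra, each lift $\hat q$ of $q$ trivialises $\D$ by $\Lambda$. Replacing $\hat q$ by $\hat q'$ changes the trivialisation by $1\pm\log(\hat q'/\hat q)$. The Teichm\"uller lift $[q]$ gives \eqref{can}, which is therefore defined over $W(K^{\sep})$.

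Let $v$ be a valuation of $\Kb$ extending $\ord_x$ for some $x\in C$, with ring $\overline\cO_v$. For $w=\sum p^j[w_j]\in W(\Kb)$ put
$$\|w\|_{n,v}=\max\big(0,-v(w_0),\dots,-v(w_{n-1})\big).$$
This is the least valuation of an $a\in\overline\cO_v$ for which $[a]w$ is integral modulo $p^n$. So its value on a sum is at most the maximum of the values, and on a product at most their sum. For vectors and matrices we take the maximum over the entries. For elements of $\D(W(\Kb))$ or its dual, we use coordinates in a basis of the lattice $\D(W(\overline\cO_v))$.

\begin{lem}\label{integral}
The vectors in $\Lambda_1$ and the functionals in $\Lambda_0^\vee$ are integral at every $v$.
\end{lem}
\begin{proof}
They are fixed by Verschiebung and by the transpose of Frobenius, respectively. These maps are $\sigma^{-1}$-linear and preserve the lattices. Hence $\|w\|_{n,v}\leq\|w\|_{n,v}/p$.
\end{proof}

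\subsection{Monodromy operators and the toroidal boundary}\label{toroidal}
Suppose that $v$ lies over $x\in S$. By Raynaud's uniformisation, $T_pA$ and $T_p(A^\vee)$ surject onto the $p$-adic completions of the period lattices. Pulling back the monodromy pairing gives the \textit{monodromy operator} $N_v\in\gl_\Z^+$. It is compatible with isogenies and is multiplied by the ramification index under base change.

If $u$ is a uniformiser at $x$, then $N_v$ comes from a horizontal endomorphism of $\D(W(k)[[u]])$, and the connection differs from one without pole by $\pm N_v\,du/u$ (see \cite[2.5]{dJ} and \cite[\S4]{KT}). Thus, over the Robba ring, $\D$ is unipotent with monodromy $\pm N_v$.

Fix a prime $\ell\neq p$ with $\ell\geq3$. Let $\Ab$ be a smooth projective toroidal compactification of the Siegel moduli space of level $\ell$, with simple normal crossings boundary $D=\sum D_j$ \cite{FC}. The Hodge line bundle is ample on the minimal compactification. It follows that $D\cdot C=O(h(A))$ for curves meeting the interior.

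The character groups of the toric parts of the fibres form a constructible sheaf $\underline X$ on $\Ab$. Its restriction to $D_j$ carries a symmetric form $B_j$. If $C$ meets $D_j$ to order $n_j$ at $x$, the monodromy pairing at $x$ is $\sum n_jB_j$ \cite[I.2, IV.5]{FC}.

Let $\mathcal Y\to\Ab$ be a normal variety whose generic point gives an ordinary abelian variety with $\Lambda/p^n$ trivialised. The $p^n$-torsion of the toric part at a point lifts uniquely to the strict henselisation. Cartier duality then gives a map from the constant sheaf $\Lambda_1/p^n$ to $\underline X/p^n$. Pulling back $\sum n_jB_j$, we obtain
\begin{equation}\label{locconst}
\text{a locally constant function}\quad \mathcal Y\times_{\Ab}\textstyle\bigcap_{n_j>0}D_j\longrightarrow\gl_\Z^+/p^n.
\end{equation}
It computes $N_v\bmod p^n$ for arcs with orders of contact $(n_j)$. Note that it is defined also at boundary points whose abelian part is not ordinary.

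\subsection{The monodromy algebra} Consider an ordinary abelian scheme over a smooth connected variety $Y/\overline\F_p$, with overconvergent $F$-isocrystal $M$. The Lie algebra of the geometric monodromy group of $M$ is a sub-$F$-isocrystal of $\End(M)$. Its slope pieces give a graded Lie subalgebra $\fg(Y)\subset\End(V)$. It is unchanged by isogenies, by finite covers and by shrinking $Y$, and it can only decrease under pullback. For $A/K$ we denote it by $\fg(A)$. Local monodromy is contained in global monodromy, so $N_v\in\fg(A)^+$.

\begin{thm}[Crew, D'Addezio]\label{parab}
The algebra $\fg(Y)$ is semisimple. The Zariski closure of the image of $\pi_1(Y)$ in $\GL(V)$ is reductive, with Lie algebra $\fg(Y)^0$.
\end{thm}
For semisimplicity see \cite{DA20}. By \cite[Theorem 1.1.1]{DA23}, the convergent monodromy group is the stabiliser of the slope filtration. Its action on the slope pieces gives the Zariski closure in question \cite{Cre}.

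\section{Heights in an isogeny class}\label{heights}
The Arakelov inequality fails in characteristic $p$, because $h(A^{(p)})=ph(A)$. We show that a short chain of isogenies restores it. The idea of integrating a piece of the Harder--Narasimhan filtration to a subgroup scheme is taken from R\"ossler \cite{Ros20} and Yuan \cite{Yua}.

\begin{prop}\label{szpiro}
There is a constant $c=c(p,g)$ with the following property. If $h(A)>c(2b+|S|+1)$, there is an isogeny $A\to A'$ over $K$, with kernel killed by $p^2$, such that $h(A')\leq\frac34h(A)$.
\end{prop}
\begin{proof}
Put $\delta=2b+|S|+1$. Let $\lambda_1>\dots>\lambda_r\geq0$ be the Harder--Narasimhan slopes of $\omega_A$, and put $\lambda_{r+1}=0$. If $c$ is large, then $\lambda_j>4pg(\lambda_{j+1}+\delta)$ for some $j$. Let $\omega'\subset\omega_A$ be the part with slopes at least $\lambda_j$, and put $\omega''=\omega_A/\omega'$. Then $p\deg\omega''<\lambda_j/4\leq h(A)/4$.

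The $p$-th power map of the Lie algebra induces a linear map $F^*\omega''^\vee\to\omega'^\vee$. As $F^*\omega''$ is nef, the image has degree at least $-p\deg\omega''$. But non-zero subsheaves of $\omega'^\vee$ have degree at most $-\lambda_j$. So the map vanishes, and $\omega''^\vee$ is the Lie algebra of a finite flat subgroup of height one in the semi-abelian model of $A$. The quotient $\pi:A\to A_1$ gives an exact sequence
$$0\to F^*\omega''\to\omega_{A_1}\xrightarrow{\pi^*}\omega_A\to\omega''\to0.$$
Hence $h(A_1)=\deg\omega'+p\deg\omega''$.

The Kodaira--Spencer map $\omega_A\to\omega_{A^\vee}^\vee\otimes\Omega^1_C(\log S)$ kills $\omega'$, because the slopes of its target are less than $\delta$. Over $K$ the kernel of $\pi$ is multiplicative, so $\pi^\vee$ is \'etale. By functoriality, the Kodaira--Spencer map of $A_1$ is zero. By \S\ref{ST}, $A_1\simeq A'^{(p)}$ for a quotient $A'$ of $A_1$ by a subgroup killed by $p$. Finally $h(A')=\frac1p\deg\omega'+\deg\omega''\leq\frac34h(A)$.
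\end{proof}

\section{Monodromy operators at places of bad reduction}\label{operators}
The first lemma is immediate from uniformisation when the abelian part of the reduction is ordinary. In general we adapt an argument of de Jong \cite{dJ}, which also underlies \cite{Tsu} and \cite{DA23}.

\begin{lem}\label{local}
Let $A$ be defined over $L=k((u))$, with monodromy operator $N$. Let $\fa\subset\gl^+$ be the smallest subspace in which $q$ takes its values. Then $N\in\fa$.
\end{lem}
\begin{proof}
Let $\cE^\dagger\subset\cE$ be the bounded Robba ring and its $p$-adic completion. Embed them in $\tilde\cE=W(\overline L)[1/p]$ by $u\mapsto[u]$, and let $\tilde\cE^\dagger\subset\tilde\cE$ be the subfield of overconvergent elements. By \cite[Proposition 8.1]{dJ}, the map $\cE\otimes_{\cE^\dagger}\tilde\cE^\dagger\to\tilde\cE$ is injective.

Put $M=\bigwedge^g\D(W(k)[[u]])\otimes\cE^\dagger$, so that $M\otimes\tilde\cE=\bigwedge^gV\otimes\tilde\cE$. Let $w$ generate $\bigwedge^g\Lambda_1$. The map $X\mapsto Xw$ identifies $\gl^+$ with the slope $g-1$ part of $\bigwedge^gV$. The subspace
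$$P=\Q_pw\oplus\fa w\oplus(\text{slopes}\leq g-2)$$
is stable under Galois and under $\fa$. Lift $q$, with values in $\fa$, to the Cohen ring of $L^{\sep}$. By \S\ref{crystal} and Galois descent, $P\otimes\tilde\cE$ comes from a horizontal subspace $P'\subset M\otimes\cE$.

Lemma \ref{integral} gives $w\in M\otimes\tilde\cE^\dagger$. Write $w=\sum m_j\otimes a_j$ with the $a_j$ linearly independent over $\cE^\dagger$. They remain independent over $\cE$, so all $m_j$ lie in $P'$. Let $M'\subset M$ be the differential submodule that they generate. It is contained in $P'$. It is also stable under $N$, as one sees over the Robba ring. Thus $Nw\in P$, which means $N\in\fa$.
\end{proof}

The use of companions in the next proof follows an idea of Koshikawa \cite{Kos}.

\begin{lem}\label{generate}
Let $k=\overline\F_p$ and $S'\subset S$. Suppose that every non-zero abelian subvariety of $A$ has bad reduction somewhere in $S'$. Then the $N_v$ with $v$ over $S'$ generate $\fg(A)$ as an ideal.
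\end{lem}
\begin{proof}
The hypothesis survives finite Galois extensions, since the sum of the conjugates of a subvariety descends. The complement of the ideal in question vanishes if it acts trivially on each simple factor of $A$. So we may assume that $A$ is geometrically simple and $S'=\{x\}$.

Descend to a finite field, and let $M$ be the overconvergent $F$-isocrystal of $A$ with coefficients in $\overline\Q_p$. After a finite extension, its arithmetic monodromy group is connected. By \cite{dJ} and \cite{Pal}, $M$ is semisimple and $\End(M)=\End(A)\otimes\overline\Q_p$. Let $E$ be the centre of $\End(A)\otimes\Q$. The isotypic components $M_\iota$ of $M$ are indexed by the embeddings $\iota$ of $E$. The operator $N_v$ is non-zero on each of them, because the rational period lattice is a non-zero $E$-vector space.

Write $\fg(A)=\ff\oplus\fc$, where $\ff$ is the ideal generated by $N_v$. The grading is induced by an element $\mu_\ff+\mu_\fc$. An irreducible constituent of $M_\iota$ is a tensor product of irreducible representations of $\ff$ and $\fc$, and $\mu-\mu_\ff-\mu_\fc$ is a scalar on $M_\iota$. Since $N_v\neq0$ there, $\mu_\ff$ has at least two eigenvalues. As $\mu$ has only two, $\mu_\fc$ is a scalar on each $M_\iota$. Hence $\mu_\fc=0$ and $\fc\subset\fg(A)^0$.

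Let $\mathcal P$ be the sum of the irreducible summands of $\bigoplus_\iota M_\iota\otimes M_\iota^\vee$ that extend across $x$. These are the summands killed by $N_v$, or equivalently by $\ff$. Thus $\mathcal P$ contains $\fc$ and has slope zero.

The Frobenius polynomials of $\bigoplus_\iota M_\iota\otimes M_\iota^\vee$ have rational coefficients. By the existence of crystalline companions on curves \cite{Abe}, every Galois conjugate of the system of Frobenius polynomials of $\mathcal P$ comes from a summand that extends across $x$. So the Frobenius polynomials of $\mathcal P$ are rational too. Their roots are $p$-adic units and are quotients of Weil numbers of the same weight. They are therefore roots of unity of bounded order. By Chebotarev's theorem, an open subgroup of the Galois group acts unipotently on $\mathcal P$. Theorem \ref{parab} now shows that the semisimple algebra $\fc$ acts nilpotently on itself. Hence $\fc=0$.
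\end{proof}

\section{Sequences of degenerating abelian varieties}\label{sequences}
Until the proof of Theorem \ref{main} we take $k=\overline\F_p$. Fix a non-principal ultrafilter on the positive integers. Limits, the symbols $O$ and $o$, and the words ``almost all $i$'' refer to it.

\begin{defn}
A \textit{sequence of size $s_i\geq1$} consists of abelian varieties $A_i$ of fixed dimension over fields $K_i=k(C_i)$ such that
$$h(A_i)+b_i+|S_i|=O(s_i).$$
Subsets $S_i'\subset S_i$ are \textit{abundant} if there is an $\epsilon>0$ such that, for almost all $i$, every non-zero abelian subvariety of $A_i$ has at least $\epsilon s_i$ bad places in $S_i'$.
\end{defn}

A choice of bases identifies all the lattices $\Lambda(A_i)$ with one lattice $\Lambda$. The limits of elements $\gamma_i\in\Gamma(A_i)$ then form a closed subgroup $\Gamma_\infty$. For each $n$, it has the same image modulo $p^n$ as almost all $\Gamma(A_i)$. We put $\fh=\Lie\Gamma_\infty$. We let $\fn(S')\subset\gl^+$ be the span of all limits $\lim N_{v_i}$ with $v_i$ over $S_i'$. Its dimension does not depend on the bases.

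We say that $A_i$ has \textit{full level} if it is principally polarised and Galois acts trivially on $A_i[\ell]$ and on $\Lambda/p^2$. In that case $\Gamma_\infty\subset\exp(p^2\fh_\Z)$.

A principally polarised sequence acquires full level over Galois extensions of bounded degree. This does not affect abundance, $\fh$, $\fn(S')$ or $\fg(A_i)$. It does not affect the size either. Indeed, the cover of level $\ell$ is tame and unramified outside $S_i$. The further cover of level $p^2$ is pulled back from a fixed finite cover of $\Ab$, \'etale outside $D$ and the Hasse divisor. Its different is therefore bounded by a fixed multiple of the pullback of these divisors.

\begin{prop}\label{span}
Let $A_i$ be a principally polarised sequence for which the sets $S_i$ are abundant. For a suitable choice of bases, $\fg(A_i)$ equals a fixed algebra $\ff$ for almost all $i$. It satisfies $\ff^0=[\ff^-,\ff^+]$, and $\fn(S')=\ff^+$ for all abundant $S_i'$.
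\end{prop}
\begin{proof}
\textit{Step 1: a generic variety.} We may assume full level. Then $\Spec K_i$ maps to the Igusa cover of level $p^2$ of the ordinary locus. Let $Y$ be the smallest closed subset containing the image for almost all $i$. It is irreducible of dimension $d\geq1$, and each proper closed subset of $Y$ is avoided for almost all $i$. Replace $Y$ by its smooth locus.

Let $\Pi\subset 1+p^2\End(\Lambda)$ be the image of $\pi_1(Y)$. Its Zariski closure is connected, since each element lies on a one-parameter subgroup. Let $\Pi_n$ be its image modulo $p^n$, and $Y_n\to Y$ the corresponding cover. Lift $\Spec K_i^{\sep}$ to the tower $(Y_n)$. This fixes the bases, and gives $\fg(A_i)\subset\fg(Y)$.

Choose a normal projective compactification $\overline Y\to\Ab$ on which every intersection of boundary components $D_j$ pulls back to a Cartier divisor. Let $\overline Y_n$ be its normalisation in $Y_n$. The Hodge line bundle is big on $\overline Y$. Hence $H\cdot C_i=O(s_i)$ for each ample divisor $H$ on $\overline Y$.

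\textit{Step 2: types.} The \textit{type} of $x\in S_i$ consists of its orders of contact $(n_j)$, together with the connected component $Z\subset\overline Y$ of the pullback of $\bigcap_{n_j>0}D_j$ that contains the image of $x$. The group $\Pi_n$ permutes transitively the connected components of the pullback $Z_n\subset\overline Y_n$ of $Z$. The function \eqref{locconst} on $Z_n$ is equivariant, so its values form one orbit. Letting $n$ grow, we get an orbit $\Pi\nu\subset\gl^+_\Z$ containing all the $N_v$ of that type. In particular $\nu\in\fg(Y)^+$.

Fix abundant sets $S_i'$ and write $\fn=\fn(S')$. Call a type \textit{frequent} if the number of places of that type in $S_i'$ is not $o(s_i)$. Since $D\cdot C_i=O(s_i)$, finitely many types account for all but an arbitrarily small multiple of $s_i$ places. So, for almost all $i$, every non-zero abelian subvariety of $A_i$ is bad at some place of frequent type.

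\textit{Step 3: the orbit of a frequent type lies in $\fn$.} Let $\epsilon_n$ be the Haar measure of the set of $\gamma\in\Pi$ with $\gamma\nu\in\fn_\Z+p^n\gl_\Z^+$. Suppose that $\epsilon_n\to0$. Let $Z'\subset Z_n$ be the union of the connected components on which \eqref{locconst} takes values in $\fn_\Z/p^n$. Choose $H$ very ample on $\overline Y$ with $H+Z$ globally generated. Then $Z'$ is a Cartier divisor, and
$$\cO(Z')|_{Z'}=\cO(Z)|_{Z'},\qquad Z'\cdot H^{d-1}=\epsilon_n|\Pi_n|\,(Z\cdot H^{d-1}).$$
Fix an integer $t\geq1$. For $0\leq j<tm$, the sheaf $\cO_{Z'}(mH-jZ')$ embeds in $\cO_{Z'}((1+t)mH)$. Therefore
\begin{align*}
h^0(\overline Y_n,mH-tmZ')&\geq h^0(\overline Y_n,mH)-tm\,h^0(Z',(1+t)mH)\\
&=\frac{|\Pi_n|m^d}{d!}\Big(H^d-dt(1+t)^{d-1}\epsilon_n\,Z\cdot H^{d-1}\Big)+o(m^d)
\end{align*}
as $m\to\infty$. Choose $n$ so that the bracket is positive. Then a multiple of $H-tZ'$ is effective.

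Let $C_i'\to\overline Y_n$ be the chosen lift of $C_i$, of degree $e_i$ over $C_i$. For almost all $i$ it is not contained in this effective divisor, so $t\,Z'\cdot C_i'\leq e_i\,H\cdot C_i$. By the definition of $\fn$, for almost all $i$ every $N_v$ with $v$ over $S_i'$ lies in $\fn_\Z+p^n\gl^+_\Z$. So all points of $C_i'$ over places of our type in $S_i'$ map into $Z'$. There are thus at most $(H\cdot C_i)/t$ such places. As $t$ is arbitrary, this contradicts frequency.

Hence $\{\gamma\in\Pi:\gamma\nu\in\fn\}$ has positive measure. It is defined by polynomial equations, so it has non-empty interior. Since the Zariski closure of $\Pi$ is connected, it is all of $\Pi$.

\textit{Step 4: conclusion.} By Theorem \ref{parab}, the span of the frequent orbits is a $\fg(Y)^0$-submodule of $\fg(Y)^+$. The non-zero degree one parts of the simple factors of $\fg(Y)$ are irreducible and pairwise non-isomorphic. So the span equals $\ff^+$, where $\ff$ is the ideal that it generates, and $\ff^0=[\ff^-,\ff^+]$. Step 3 gives $\ff^+\subset\fn$.

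By Step 2 and Lemma \ref{generate}, $\fg(A_i)\subset\ff$ for almost all $i$. Thus $\fn=\ff^+$. Since $\fn$ is spanned by limits of elements of $\fg(A_i)^+$, we get $\fg(A_i)^+=\ff^+$. The parts of degree $\pm1$ of a semisimple algebra have equal dimension. Hence $\fg(A_i)^-=\ff^-$ and $\fg(A_i)=\ff$.
\end{proof}

Let $q_i$ be the Serre--Tate class of $A_i$. Consider the functionals $a:\gl^+_\Z\to\Z_p$ such that, for each $n$, we have $a(q_i)\equiv0\bmod p^n$ for almost all $i$. Define $\fa^+\subset\gl^+$ to be their common kernel. It is stable under $\Gamma_\infty$.

\begin{lem}\label{ninq}
Assume full level. Let $v_i$ lie over places $x_i\in S_i$ at which the Hasse invariant and the equation of $D$ vanish to bounded order. Then $\lim N_{v_i}\in\fa^+$.
\end{lem}
\begin{proof}
Identify the completed local rings at the $x_i$ with $k[[u]]$. Let $\cO^*$ be their ultraproduct and $k^*$ the ultrapower of $k$. We obtain a map $\Spec\cO^*\to\Ab$. The valuation ring $\cO^*$ has $k^*[[u]]$ as a quotient, and $\cO'=\cO^*[1/u]$ is a valuation ring with residue field $k^*((u))$. By the hypothesis, the pullback to $\cO'$ is an ordinary abelian scheme. Let $A^*/k^*((u))$ be its closed fibre, with the induced basis of $\Lambda$. By \eqref{locconst}, applied to the normalisations of $\Ab$ in the Igusa tower, the monodromy operator of $A^*$ is $\lim N_{v_i}$.

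Let $a$ kill $\fa^+$. Modulo $p^n$, the class $a(q)$ is represented by a unit of the strict henselisation of $\cO'$. This unit is a $p^n$-th power in the ultrapower of $k((u))^{\sep}$, which is separable over the fraction field of $\cO'$. So it is a $p^n$-th power in the strict henselisation, and hence in $k^*((u))^{\sep}$. Thus $a$ kills the Serre--Tate class of $A^*$, and Lemma \ref{local} applies.
\end{proof}

\section{The Lie algebra of the limiting monodromy group}\label{bracket}
In this section $A_i$ is a sequence of size $s_i$ with full level. We often omit the index $i$.

\subsection{Moderate Witt vectors} For $w\in W(\Kb)$, let $\|w\|_n$ be the sum over $x\in C$ of the average of $\|w\|_{n,v}$ over $v\mid x$. A sequence $w_i\in W(\Kb_i)$ defines an element of the Witt ring $\cB$ of the ultraproduct of the fields $\Kb_i$. We call it \textit{moderate} if there is a polynomial $Q$ such that, for each $n$,
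$$\|w_i\|_n\leq Q(n)s_i\quad\text{for almost all }i.$$
Moderate elements form a $\Z_p$-algebra, and $w$ is moderate if $pw$ is. They are stable under power series over $\Z_p$ whose reduction modulo $p^n$ is a polynomial of degree $O(n)$. The inverse of a moderate unit $[w_0](1+pw')$ is moderate, by the product formula and the geometric series. A basis of $\D(W(\Kb))$ is \textit{moderate} if it and its dual basis satisfy the same kind of bound.

Let $\mathbf e$ be the chosen basis of $\Lambda$, viewed as a basis of $\D(W(\Kb))$. We write bases as row vectors.

\begin{lem}\label{basis}
We can write $\mathbf e=\mathbf m\,z\exp(y)$, where:
\begin{enumerate}
\item $\mathbf m$ is a moderate basis of $\D(W(K))$;
\item $z$ is a moderate matrix over $W(K^{\sep})$, congruent to $1$ modulo $p^2W(\Kb)$, and $y\in\gl_\Z^-\otimes W(K^{\sep})$;
\item $\gamma(z)=z\rho(\gamma)$ and $\gamma(y)=\rho(\gamma)^{-1}y\rho(\gamma)$ for all $\gamma$ in the Galois group;
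\item outside a set $\Sigma$ of $O(s_i)$ places, $\mathbf m$ is an integral basis and $z$ is integral.
\end{enumerate}
\end{lem}
\begin{proof}
Let $E$ be an effective divisor of degree $h(A)+2b+1$. Since the Hodge bundles are nef, all slopes of $F^{n*}\cH$ are at least $-p^nh(A)$. Hence $\cH(E)$ is globally generated and $H^1(C,F^{n*}(\cH(E)))=0$ for all $n$. Twist $\D(W_n\cO_C)$ by the Teichm\"uller lift of $\cO(E)$. The kernels of the transition maps are $F^n_*F^{n*}(\cH(E))$, so sections of $\cH(E)$ lift to the inverse limit.

Lift $2g$ generically independent sections to obtain $\mathbf m$. Its poles are bounded by $E$. Its determinant in $\det(\cH(E))$ has a divisor of zeros $E'$ of degree $2g\deg E$. Modulo $p^n$, the poles of the dual basis are bounded by $nE'$. So $\mathbf m$ is moderate.

Write $\mathbf e=\mathbf m\Phi$, and reorder $\mathbf m$ so that the lower right $g\times g$ block $\Phi_{11}$ is invertible. There is a unique factorisation
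$$\Phi=\begin{pmatrix}z_{00}&\Phi_{01}\\0&\Phi_{11}\end{pmatrix}\begin{pmatrix}1&0\\y&1\end{pmatrix}=z\exp(y).$$
By Lemma \ref{integral}, the blocks $\Phi_{01}$, $\Phi_{11}$ and $z_{00}^{-1}=(\Phi^{-1})_{00}$ are moderate. So $z$ is moderate. Uniqueness and $\gamma(\Phi)=\Phi\rho(\gamma)$ give (3).

Since $\rho\equiv1\bmod p^2$, the first two Witt components of $z$ lie in $K$. Let $z'$ be the matrix over $W(K)$ with these components and zeros afterwards. Let $\Sigma$ consist of the supports of $E$ and $E'$, and the zeros and poles of the reductions of $\det\Phi_{11}$ and $\det z_{00}$. Replacing $(\mathbf m,z)$ by $(\mathbf mz',z'^{-1}z)$ finishes the proof.
\end{proof}

If $A_i$ is a product, we make these choices factor by factor. Define $\fa^-\subset\gl^-$ to be the common kernel of the functionals $a:\gl_\Z^-\to\Z_p$ for which $a(y)$ is moderate. It is stable under $\Gamma_\infty$ by (3).

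\subsection{The bracket relation}
\begin{thm}\label{sen}
We have $[\fa^-,\fa^+]\subset\fh$. Consequently $\fq=\fa^-\oplus(\fh+\Q_p\mu)\oplus\fa^+$ is a Lie algebra.
\end{thm}
\begin{proof}
We compute the descent datum of $\D$ from $K^{\perf}$ to $K$ in two bases.

\textit{Step 1: an almost invariant basis.} Choose a complement $\fc$ to $\fh_\Z$ in $\End(\Lambda)$. We can write uniquely
$$z=\exp(\kappa)\exp(\eta),\qquad\kappa\in p^2\fc\otimes W(\Kb),\quad\eta\in p^2\fh_\Z\otimes W(\Kb).$$
Indeed, $(z-1)/p^2$ is a power series in $(\kappa+\eta)/p^2$. Its linear term is the identity and its terms of degree $j$ are divisible by $p^{j-1}$. The inverse series has the same form. It follows that $\kappa$ and $\eta$ are moderate and integral outside $\Sigma$, and that modulo $p^n$ they depend only on $z\bmod p^n$.

Fix $n$. For almost all $i$, the image of $\rho$ lies in $\exp(p^2\fh_\Z)$ modulo $p^n$. By Lemma \ref{basis}(3) and the Campbell--Hausdorff formula, $\kappa$ is then Galois invariant modulo $p^n$. So $\beta=\mathbf m\exp(\kappa)$ is a moderate basis, its reduction modulo $p^n$ lies in $\D(W_n(K^{\perf}))$, and
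\begin{equation}\label{two}
\mathbf e=\beta\exp(\eta)\exp(y).
\end{equation}

\textit{Step 2: the descent datum.} Choose a separating element $t\in K$ of degree at most $b+1$. Let $R$ be the $p$-adic completion of $W(\Kb)[T^{1/p^\infty}]/(T)$. We write its elements as $\sum w_\alpha T^\alpha$ with $\alpha\in\Z[1/p]\cap[0,1)$. There is a homomorphism of $K^{\sep}$-algebras
$$\Kb\to R/p,\qquad t^{1/p^j}\mapsto t^{1/p^j}+T^{1/p^j}.$$
It lifts uniquely to $\tau:W(\Kb)\to R$. Both $\tau$ and the inclusion are morphisms of divided power thickenings over $K^{\sep}$. So $\tau$ induces a semilinear map
$$\tau:\D(W(\Kb))\to\D(R)=\D(W(\Kb))\otimes R.$$
By \S\ref{crystal}, $\tau(\mathbf e)=\mathbf e(1+\xi)$, where $\xi=\pm\log(\tau[q]/[q])\in\gl^+_\Z\otimes pR$.

We have $\xi_0=0$. The Frobenius lift $T\mapsto T^p$ of $R$ multiplies $\xi$ by $p$, so $\sigma(\xi_{\alpha/p})=p\xi_\alpha$ for $\alpha<1$. Put $\theta=\sigma(\xi_{1/p})/p$. Then
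\begin{equation}\label{xi}
\xi_{1/p^m}=p^m\sigma^{-m}(\theta),\qquad \xi_\alpha\equiv0\bmod p^m\quad\text{for }\alpha<p^{1-m}.
\end{equation}
To compute $\tau[q]/[q]$ modulo $p^2$, raise a lift of $\tau(q^{1/p})/q^{1/p}$ to the $p$-th power. This gives $\theta\equiv\pm q^{-1}dq/dt\bmod p$. So the $\Z_p$-linear map $q\mapsto\theta$ is injective modulo $p$, and therefore modulo each $p^n$. If $X_1,\dots,X_r$ is a basis of $\fa^+_\Z$, it follows that
$$\theta=\sum_{a=1}^r\theta_aX_a\quad\text{with }\theta_1,\dots,\theta_r\in\cB\text{ linearly independent over }\Q_p.$$

\textit{Step 3: the descent datum has small poles in the basis $\beta$.} Write $\tau(\beta)=\beta\Psi$. We claim that the coefficients $\Psi_\alpha$ are moderate, with a polynomial independent of $\alpha$.

Enlarge $\Sigma$ to contain $S$ and the zeros and poles of $t$ and $dt$. Put $e_x=2|\ord_xdt|+|\ord_xt|+2$ for $x\in\Sigma$, and $e_x=0$ otherwise. Then $\sum e_x=O(s_i)$. Let $u$ be a uniformiser at $x$ and put $T'=T/u^{e_x}$. Taylor expansion with respect to $t$ sends $\cO_x$ into $\cO_x[[T']]$. For $x\in\Sigma$, it sends $u$ into $u(1+T'\cO_x[[T']])$. Outside $\Sigma$ the assertion holds because $t$ is \'etale. On $\Sigma$ it follows by solving $t(u(1+Z))=t(u)+T$ for $Z$.

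Let $R_v\subset R$ be the subring of series for which every $[u^{e_x\alpha}]w_\alpha$ lies in $W(\overline\cO_v)$. By the previous paragraph, $\tau$ restricts to a morphism of log thickenings $W(\cO_x^{\perf})\to R_v$. Moreover $\tau[u^a]/[u^a]$ is a unit of $R_v$ for $x\in\Sigma$ and $a\in\Z[1/p]$.

Now work modulo $p^n$, where $\beta$ is defined over $K^{\perf}$. Put $a=\|\beta\|_{n,v}$, which is zero outside $\Sigma$. Then $[u^a]\beta$ lies in $\D(W_n(\cO_x^{\perf}))$. By the crystal property, $[u^a]\tau(\beta)$ lies in $\D(R_v/p^n)$. Hence
$$\|\Psi_\alpha\|_{n,v}\leq\|\beta\|_{n,v}+\|\beta^\vee\|_{n,v}+e_x.$$
Summing over $x$ proves the claim.

\textit{Step 4: linearisation.} Applying $\tau$ to \eqref{two} gives
\begin{equation}\label{four}
\big(e^{-\eta}\Psi e^{\eta}\big)\big(e^{-\eta}e^{\tau\eta}\big)=\big(e^y(1+\xi)e^{-y}\big)\big(e^{y-\tau y}\big).
\end{equation}
For $m\geq2$, pass to the $p$-torsion-free ring $R_m=R/(T^{1/p^{m-1}})$. The map $\tau$ agrees with the inclusion on $(K^{\sep})^{1/p^{m-1}}$ in $R_m/p$. Hence it agrees with the inclusion on $W(K^{\sep})$ in $R_m/p^m$. So $\tau$ fixes $\mathbf m$, $z$ and $y$ modulo $p^m$, and then also $\kappa$, $\eta$ and $\beta$. Together with \eqref{xi}, this shows that all four factors in \eqref{four} are $1$ modulo $p^m$.

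Modulo $p^{2m-1}$, equation \eqref{four} is therefore additive. The second factor contributes an element of $\fh_\Z\otimes R_m$ and the fourth an element of $\gl^-_\Z\otimes R_m$. Take the coefficient of $T^{1/p^m}$ and divide by $p^m$. With $r_m=p^{-m}e^{-\eta}\Psi_{1/p^m}e^\eta$, we obtain
\begin{equation}\label{key}
\sigma^{-m}(\theta)+[y,\sigma^{-m}(\theta)]\equiv r_m\quad\bmod\ \big(\fh_\Z+\gl^-_\Z+p^{m-1}\End(\Lambda)\big)\otimes\cB.
\end{equation}
By Step 3, $\|r_m\|_m\leq Q(m)s_i$ for a polynomial $Q$. The $\gl^+$-component of \eqref{key} gives the same bound for $\|\sigma^{-m}\theta\|_{m-1}$.

\textit{Step 5: separating the $X_a$.} Let $\psi:\gl^0_\Z\to\Z_p$ be a functional that kills $\fh_\Z$, and put $y_a=\psi([y,X_a])$. The $\gl^0$-component of \eqref{key} gives
$$\sum_a\sigma^{-m}(\theta_a)\,y_a\equiv\psi(r_m^0)\mod p^{m-1}.$$
The fixed field of $\sigma$ in $\cB[1/p]$ is $\Q_p$. Since the $\theta_a$ are independent over it, the Moore determinant $\Delta=\det(\sigma^{-j}\theta_a)_{0\leq j<r,\,1\leq a\leq r}$ is non-zero. Write $\Delta=p^c\Delta'$ with $\Delta'$ a unit.

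Apply Cramer's rule to the congruences for $m,m+1,\dots,m+r-1$. It expresses $y_a$ modulo $p^{m-1-c}$ in terms of the inverse of $\sigma^{-m}\Delta'$ and of quantities bounded in Step 4. The determinant $\sigma^{-m}\Delta$ is itself a polynomial in those quantities. So $\|y_a\|_{m-1-c}/s_i$ is bounded by a polynomial in $m$, and $y_a$ is moderate. By the definition of $\fa^-$, this says that $\psi([\fa^-,X_a])=0$. As $\psi$ and $a$ were arbitrary, the theorem follows.
\end{proof}

\subsection{Isogenies of small height}
\begin{prop}\label{small}
Let $0\subset W_0\subset\dots\subset W_r=V$ be a $\fq$-stable flag, and put $\Lambda^{(n)}=\sum_jp^{nj}(W_j\cap\Lambda)$. There is a polynomial $Q$ such that, for each $n$ and almost all $i$, the lattice $\Lambda^{(n)}$ corresponds to an isogeny $A_i\to A_{i,n}$ over $K_i$ with $h(A_{i,n})\leq Q(n)s_i$.
\end{prop}
\begin{proof}
The lattice $\Lambda^{(n)}$ is stable under $p^{nr}\End(\Lambda)$ and under every endomorphism of $\Lambda$ that preserves the flag. So it is graded, and it is stable under $\Gamma(A_i)$ and $q_i$ for almost all $i$. This gives the isogeny.

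We may assume that $\mathbf e$ is adapted to the flag. Using a complement to $\fa_\Z^-$, write $y=y'+y''$ with $y'\in\fa^-_\Z\otimes W(\Kb)$ and $y''$ moderate. The basis
$$\mathbf b=\mathbf e\exp(-y')=\mathbf m\,z\exp(y'')$$
is moderate and adapted to the flag. So $\Lambda^{(n)}\otimes W(\Kb)$ has a basis of the form $p^{nj(a)}\mathbf b_a$ with $0\leq j(a)\leq r$.

Modulo $p$, the functionals $p^{-nj(a)}\mathbf b_a^\vee$ identify $\cH(A_{i,n})\otimes\Kb$ with $\Kb^{2g}$. At each $v$, the Dieudonn\'e lattice of $A_{i,n}$ is contained in that of $A_i$. So these functionals have poles of order at most $\|\mathbf b^\vee\|_{nr+1,v}$. On a finite cover of $C$, the Hodge bundle of $A_{i,n}$ therefore embeds in $\cO(E)^{2g}$, where $E$ has normalised degree at most $\|\mathbf b^\vee\|_{nr+1}$. Hence $h(A_{i,n})\leq g\|\mathbf b^\vee\|_{nr+1}$.
\end{proof}

\section{Uniform monodromy theorem for abelian varieties and K3 surfaces}\label{final}
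\subsection{The case of many bad places}
\begin{prop}\label{many}
Let $A_i=A_i'\times A_i''$ be a sequence of size $s_i$ with principally polarised factors. Suppose that the bad places of $A_i'$ are abundant for $A_i'$, and that $A_i''$ has $o(s_i)$ bad places. Choose bases for $A_i'$ as in Proposition \ref{span}, so that $\fg(A_i')=\ff$, and choose any bases for $A_i''$. Then $\ff^0\oplus0\subset\fh$.
\end{prop}
\begin{proof}
We may assume full level. Write $V=V'\oplus V''$. Consider the bad places of $A_i'$ at which $A_i''$ has good reduction, and at which the Hasse invariant and the equation of $D$ vanish to order at most a large constant. These are abundant for $A_i'$. By Proposition \ref{span} and Lemma \ref{ninq},
$$\ff^+\oplus0\subset\fa^+.$$
Let $\fq'$ be the image of $\fq$ in $\End(V')$. We claim that no non-zero $X\in\ff^+$ is orthogonal to $\fq'^-$ under the trace form.

Suppose that there is such an $X$, and scale it so that $\ff_\Z^+=\Z_pX\oplus\mathfrak k$. For reasons of degree, $X$ lies in the kernel of the trace form on $\fq'$. By Cartan's criterion, this kernel is a solvable ideal. Thus $X=[\mu,X]$ lies in $[\fq',\operatorname{rad}\fq']$, which kills every simple $\fq'$-module. Let $(W_j)$ be a Jordan--H\"older flag of $V'$. Then $XW_j\subset W_{j-1}$.

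Apply Proposition \ref{small} to the flag $(W_j\oplus V'')$. We get isogenies $A'_i\to A'_{i,n}$ with $h(A_{i,n}')\leq Q(n)s_i$, such that $X$ is divisible by $p^n$ on $\Lambda(A'_{i,n})$. Now apply Proposition \ref{szpiro} repeatedly. After $O(\log n)$ steps we reach an abelian variety $B_{i,n}$ whose height is $O(s_i)$, with a constant independent of $n$. On its lattice, $X$ is divisible by $p^{n-O(\log n)}$.

Choose $n_i\to\infty$ slowly enough that $B_i=B_{i,n_i}$ is defined for almost all $i$. This is a sequence of size $s_i$ with abundant bad places. In bases of the lattices $\Lambda(B_i)$, the operator $X$ tends to zero. Every $N_v$ lies in $\Z_pX\oplus\mathfrak k$. So every limit of monodromy operators of the $B_i$ lies in the limit, in the Grassmannian, of the subspaces $\mathfrak k[1/p]$. These limits thus span a space of dimension less than $\dim\ff^+$.

On the other hand, replacing $B_i$ by $(B_i\times B_i^\vee)^4$ changes neither this dimension nor $\dim\fg(B_i)^+$. By Proposition \ref{span} the two dimensions are equal. But $\dim\fg(B_i)^+=\dim\ff^+$, because $B_i$ is isogenous to $A_i'$. This contradiction proves the claim.

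Decompose $\End(V')=\ff\oplus\ff^\perp$ as a graded $\ff$-module. By the claim, the projection $\operatorname{pr}:\fa^-\to\fq'^-\to\ff^-$ is surjective. Let $X'\in\fa^-$ and $X\in\ff^+$. By Theorem \ref{sen}, $[X',X]$ lies in $\fh$, and it vanishes on $V''$. By Theorem \ref{parab}, the logarithms of all elements of $\Gamma(A_i')$ lie in $\ff^0$, so the image of $\fh$ in $\End(V')$ lies in $\ff^0$. Hence $[X',X]=[\operatorname{pr}X',X]$. We conclude that $\fh$ contains $[\ff^-,\ff^+]=\ff^0$.
\end{proof}

\subsection{Two lemmas on compact groups} The first is a standard specialisation argument; compare \cite[8.18]{Kat90}.

\begin{lem}\label{special}
Let $U\to B$ be a smooth morphism of irreducible varieties with geometrically connected fibres, and consider a $\Z_p$-local system on $U$. For all points in a dense open subset of $B$, the monodromy group of the geometric fibre is conjugate to the monodromy group $\Gamma$ of the geometric generic fibre.
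\end{lem}
\begin{proof}
Shrink $B$ so that it is smooth. A finite \'etale cover of $U$ that splits on the geometric generic fibre comes from $B$. So the monodromy group of every geometric fibre is contained in $\Gamma$. The Frattini subgroup of the compact $p$-adic Lie group $\Gamma$ is open. Hence equality can be tested modulo a fixed $p^n$. It holds on a dense open subset, because the number of geometric components of the fibres of the cover of level $p^n$ is generically constant.
\end{proof}

\begin{lem}\label{rigid}
Let $\Gamma_i$ be closed subgroups of $G=\GL(\Lambda_0)\times\GL(\Lambda_1)$ with limit $\Gamma_\infty$, and put $\fl=\Lie\Gamma_\infty$. If $\Lie\Gamma_i\subset\fl$ for almost all $i$, then almost all $\Gamma_i$ are conjugate to $\Gamma_\infty$ in $G$.
\end{lem}
\begin{proof}
Choose $r\geq2$ with $U=\exp(p^r\fl_\Z)\subset\Gamma_\infty$. For almost all $i$, the kernel of reduction modulo $p^r$ on $\Gamma_i$ is contained in $U$ and has the same image as $U$ modulo $p^{r+1}$. Since $U$ is a uniform pro-$p$ group, this kernel equals $U$. So the groups $\Gamma_i/U$ are identified with one finite group, their image modulo $p^r$. Its embeddings in the $p$-adic Lie group $N_G(U)/U$ converge to the embedding given by $\Gamma_\infty$. Nearby homomorphisms from a finite group to a $p$-adic Lie group are conjugate, because $H^1$ with coefficients in the Lie algebra vanishes.
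\end{proof}

\subsection{Proofs of the main results}
\begin{proof}[Proof of Theorem \ref{main}]
By spreading out and Lemma \ref{special}, we may take $k=\overline\F_p$. We first prove the following claim by induction on $r$.

\smallskip
\textit{Let $A_i=\prod_{j=1}^rB_{ij}$ be defined over curves of bounded genus. Suppose that each $B_{ij}$ is principally polarised, has dimension independent of $i$, is isogenous to a power of a simple abelian variety, and satisfies $h(B_{ij})=O(|S(B_{ij})|+1)$. Then, in suitable bases, $\Gamma(A_i)$ is the same for almost all $i$.}
\smallskip

The case $r=0$ is empty. Put $s_i=1+\max_j|S(B_{ij})|$. If $s_i$ is bounded, then so is the height. Principally polarised semi-stable abelian varieties of bounded dimension and height, over curves of bounded genus, form a family of finite type \cite[V.4]{FC}. The claim then follows from Lemma \ref{special} and Noetherian induction.

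Suppose that $s_i\to\infty$. Let $A_i''$ be the product of the factors with $o(s_i)$ bad places, and let $A_i'\neq0$ be the product of the others. By induction we can choose bases in which $\Gamma(A_i'')$ is a fixed group, with Lie algebra $\fh''$. Choose bases for $A_i'$ by Proposition \ref{span}, and put $\fl=\ff^0\oplus\fh''$. By Theorem \ref{parab}, $\Lie\Gamma(A_i)\subset\fl$. Taking logarithms of elements congruent to $1$ modulo $p^2$, we get $\fh\subset\fl$. Conversely, $\fh$ surjects onto $\fh''$, and it contains $\ff^0\oplus0$ by Proposition \ref{many}. So $\fh=\fl$, and Lemma \ref{rigid} proves the claim.

Now suppose that the theorem fails, and take $A_i$ with pairwise non-conjugate images. By Proposition \ref{szpiro}, $A_i$ is isogenous to a product of simple abelian varieties $A_{ij}$ with $h(A_{ij})=O(|S(A_{ij})|+1)$. The number and dimensions of the factors are the same for almost all $i$. Apply the claim to $B_{ij}=(A_{ij}\times A_{ij}^\vee)^4$, whose product is isogenous to $A_i^8$.

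We obtain a compact group $\Gamma$, a quotient of almost all the Galois groups, such that the $\Gamma$-module $T_pA_i[1/p]^{\oplus8}$ does not depend on $i$. The same is then true of $T_pA_i[1/p]$. This module is semisimple by Theorem \ref{parab}. By the Jordan--Zassenhaus theorem, it contains finitely many isomorphism classes of $\Gamma$-stable lattices. So two of the images are conjugate in $\GL_g(\Z_p)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{open}]
The Lie algebra of a Zariski dense closed subgroup of $\GL_g(\Z_p)$ strictly contains $\mathfrak{sl}_g$. Such a subgroup is therefore open, and (1) follows from Theorem \ref{main}.

For (2), apply Theorem \ref{main} to $A\times A'$, and put $M=\End(T_pA\oplus T_pA')$. For each of the finitely many possible images $\Gamma$, compactness gives an $n$ such that $(M/p^n)^\Gamma$ and $M^\Gamma$ have the same image in $M/p$. Take the largest such $n$. An isomorphism modulo $p^n$ is then congruent modulo $p$ to an equivariant map $T_pA\to T_pA'$. This map is an isomorphism by Nakayama's lemma.
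\end{proof}

\begin{proof}[Proof of Corollary \ref{k3}]
The abelian variety $\KS(X)$ is ordinary, and its dimension depends only on $n$. The K3 crystal is a sub-$F$-crystal of the endomorphisms of its Dieudonn\'e crystal \cite{MP}. So $\rho_X$ is the action of $\Gamma(\KS(X))$ on a lattice in a subrepresentation of $\gl^0$. By Theorem \ref{main}, there are finitely many possibilities for this group together with its semisimple representation $\gl^0$. Each has finitely many isomorphism classes of subrepresentations. The Jordan--Zassenhaus theorem again finishes the proof.
\end{proof}

\end{document}
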